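\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm, a4paper]{geometry}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathcal{E}}
\def\ep{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Eventual regularity for supercritical NLS]{Large global solutions for energy-supercritical nonlinear Schr\"odinger equations, eventual regularity and scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q55}
\keywords{Nonlinear Schr\"odinger equation, energy-supercritical, weak solution, partial regularity, scattering}

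\begin{abstract}\noindent
This paper concerns the defocusing energy-supercritical nonlinear Schr\"odinger equation
$$
i\partial_t u+\Delta u=|u|^pu,\quad (t,x)\in\R^{d+1},
$$
with $d\ge3$ and $p>\frac4{d-2}$, whose smooth solutions can blow up. We prove that smooth localized data of arbitrary size lead to global weak solutions which are regular after a finite time and scatter strongly in $H^1$. For radial data this holds in every dimension for all even $p$, and in dimension three for all $p>4$. Without any symmetry it holds for $d=3$ and $4<p<\frac92$. In the radial three-dimensional case, the singular times form a compact set of Hausdorff dimension at most $1-\frac2p$. In all these cases, a classical solution which survives past a time determined by the size of its data is global and scatters, with no a priori assumption on the critical norm.
\end{abstract}

\maketitle

\tableofcontents

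\section{Introduction}
We study the long time behavior of large solutions to the defocusing nonlinear Schr\"odinger equation (NLS) in dimensions $d\ge3$:
\begin{equation}\label{NLS}
\left\{\aligned
&i\partial_tu+\Delta u=|u|^pu,\\
&u(0,x)=u_0(x),
\endaligned\right.
\end{equation}
where $u:\R\times\R^d\to\C$. The symmetry $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the $\dot H^{s_c}$ norm of the data, where
$$
s_c=\frac d2-\frac2p.
$$
Regular solutions conserve the mass and the energy,
$$
M(u)=\int|u|^2\,dx,\qquad E(u)=\int|\nabla u|^2+\frac2{p+2}|u|^{p+2}\,dx.
$$

When $0<s_c<1$, all $H^1$ solutions are global and scatter, by Ginibre and Velo \cite{GV-scat}. For the three-dimensional cubic equation this is now known in $H^s$ for every $s>s_c$; see Dodson \cite{Do-rad} for radial data and Su and Zhao \cite{SZ} for general data. Scattering also holds when $s_c=1$; see \cite{Bo99,CKSTT08} for $d=3$.

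In the energy-supercritical case $s_c>1$, the general large data results have been conditional. Following Kenig and Merle \cite{KM}, one assumes that
\begin{equation}\label{apriori}
\sup_{0\le t<T_{max}}\|u(t)\|_{\dot H^{s_c}}<\infty
\end{equation}
and deduces global existence and scattering; see Killip and Visan \cite{KV}. Beceanu, Deng, Soffer and Wu replaced \eqref{apriori} by conditions on the data. In \cite{BDSW2}, building on Tao \cite{Tao}, they showed for a range of $s_c<1$ that radial \emph{outgoing} data lead to global scattering solutions even if they are rougher than $\dot H^{s_c}$. In \cite{BDSW3} they obtained such solutions for $s_c>1$, for data which are small in a weaker norm.

Bourgain \cite{Bo00} conjectured that global existence and scattering hold for all smooth localized data when $s_c>1$. This is false. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed radial solutions which blow up in finite time, for $(d,p)=(5,8),(6,4),(8,2),(9,2)$. Non-radial examples were given in \cite{CGSS}. Recently Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} obtained blow-up from smooth, radial, compactly supported data, for certain powers in dimensions $3$, $4$ and $5$.

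On the other hand, global weak solutions have long been known to exist; see \cite{GV-weak,Caz}. It is therefore natural to ask what they look like after blow-up, and whether the scattering part of the conjecture survives. For the Navier--Stokes equations the analogous question was answered by Leray \cite{Le}. His weak solutions are regular for large times, and their singular times have dimension at most $\frac12$; see also Scheffer \cite{Sch} and Caffarelli, Kohn and Nirenberg \cite{CKN}. Those results depend on dissipation. Equation \eqref{NLS} is reversible, and a singularity may emit radiation which is too rough for the local theory in $\dot H^{s_c}$. We know of no earlier result of Leray's type for \eqref{NLS}.

We prove such results here. We take from \cite{BDSW2} the principle that rough outgoing waves are harmless. The new point is that the rough waves created by a singularity \emph{become outgoing by themselves}, so that no such condition has to be imposed on the data. Throughout, we assume that $p>\frac4{d-2}$ and
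\begin{equation}\label{data}
u_0\in H^\infty(\R^d),\qquad xu_0\in L^2(\R^d).
\end{equation}
By the \emph{classical solution} we mean the maximal solution in $C([0,T_{max});H^m)$, with $m=[\frac d2]+1$. For the powers considered below it exists, and it continues as long as it is bounded. Our first statement holds uniformly up to the blow-up time.

\begin{prop}\label{prop:intro}
Let $p$ be even. There is a Banach space $Y_+\subset H^1\cap L^\infty$ of radial functions in which \eqref{NLS} is locally solvable forward in time, and such that every radial classical solution satisfies
$$
\sup_{0\le t<T_{max}}\big\|e^{ih\Delta}u(t)\big\|_{Y_+}\lesssim_{u_0} h^{-C_0},\qquad 0<h\le1,
$$
where $C_0$ depends only on $d$ and $p$.
\end{prop}

Thus only the wave emitted in the recent past can be dangerous. We show that if its energy is $\ep=\tau^K$, with $K$ large and $\tau$ small, then after waiting for a time $\tau$ the newly emitted wave has energy $O(\tau\ep)$. This is where the defocusing sign is used. The waiting times are summable, and at their end the whole solution lies in $Y_+$. Without symmetry we use a different iteration, in which the small quantity is the mass of the recently emitted wave.

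We construct weak solutions in the usual way, by weakening the nonlinearity where $|u|\ge k$ and letting $k\to\infty$ along a subsequence. We call any solution so obtained a \emph{limit solution}; see Section \ref{sec:trunc}. Limit solutions exist globally, conserve the mass, satisfy $E(u(t))\le E(u_0)$, and agree with the classical solution on $[0,T_{max})$. A time is \emph{regular} if it has a neighborhood $I$ with $u\in L^\infty(I\times\R^d)$. The other times form a closed set $S$.

Our main results are the following.

\begin{thm}\label{thm:main}
Let $u_0$ satisfy \eqref{data}, and assume one of the following:
\begin{itemize}
\item[(a)] $d\ge3$, $p>\frac4{d-2}$ is an even integer, and $u_0$ is radial;
\item[(b)] $d=3$, $p>4$, and $u_0$ is radial;
\item[(c)] $d=3$ and $4<p<\frac92$.
\end{itemize}
Then there is $T_*<\infty$ such that every limit solution $u$ of \eqref{NLS} is bounded on $\{|t|\ge T_*\}\times\R^d$. Moreover, there exist $u^\pm\in H^1(\R^d)$ such that
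$$
\lim_{t\to\pm\infty}\big\|u(t)-e^{it\Delta}u^\pm\big\|_{H^1(\R^d)}=0.
$$
\end{thm}

\begin{thm}\label{thm:dim}
In case \textup{(b)}, the set $S$ of singular times of a limit solution is compact, and its Hausdorff dimension is at most $s_c-\frac12=1-\frac2p$.
\end{thm}

\begin{cor}\label{cor:main}
In each of the cases \textup{(a)--(c)}, either $T_{max}\le T_*$, or the classical solution is global forward in time and scatters in $H^m$, and hence in $\dot H^{s_c}$.
\end{cor}

\begin{remark}
Some comments on these results follow.
\begin{itemize}
\item[(1).] The data may have any size, and $T_*$ depends only on $d$, $p$ and bounds for finitely many of the norms in \eqref{data}. Case (a) contains every energy-supercritical equation \eqref{NLS} with a polynomial nonlinearity, including those of \cite{MRRS}. In view of \cite{BCGS}, the set $S$ can be nonempty.

\item[(2).] On each component of $\R\setminus S$, the solution is continuous in $H^1$, conserves the energy, and is determined by its value at one time. In case (a), $u(t)\in Y_+\subset C^2(\R^d)$ for $t\ge T_*$. A radial solution is bounded away from the origin, so its singular set in space-time is $S\times\{0\}$.

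\item[(3).] Corollary \ref{cor:main} excludes blow-up in infinite time. In particular \eqref{apriori} holds automatically for global classical solutions.

\item[(4).] We do not prove that the continuation past a singularity is unique, or that no energy is lost at singular times. Non-radial data with $p\ge\frac92$ or $d\ge4$, and the size of $S$ outside case (b), are left open.

\item[(5).] Several tools are borrowed. The separation of the distant and the recent past in Duhamel's formula appears in \cite{Bo99,Tao}, and the smoothing effect of spatial decay in \cite{HNT}. Relative energies were used for supercritical equations by Struwe \cite{St}. The pseudo-conformal energy of one part of a solution was used by Dodson \cite{Do-crit}. The logarithmic interpolation in Section \ref{sec:rad3} is in the manner of Brezis and Gallou\"et \cite{BG}.
\end{itemize}
\end{remark}

\textbf{Organization of the paper.} Section 2 contains linear estimates, the construction of limit solutions and the local conservation laws. In Section 3 we define the outgoing waves and prove Proposition \ref{prop:intro}. In Section 4 we prove the decay of the recently emitted wave, which settles case (a). Section 5 treats cases (b) and (c). The main theorems are deduced in Section 6.

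\section{Preliminary}

\subsection{Some notations}
Implicit constants may depend on $d$, $p$ and $u_0$, but never on the truncation level $k$. We write $\|\cdot\|_r$ for the norm of $L^r(\R^d)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $0\le\chi_{\le a}\le1$ be the dilate of a fixed smooth radial cutoff, equal to $1$ for $|x|\le a$ and to $0$ for $|x|\ge2a$, and let $\chi_{\ge a}=1-\chi_{\le a}$. The Fourier multiplier $P_{\le N}$ has symbol $\chi_{\le N}$. We put $P_1=P_{\le1}$, and $P_N=P_{\le N}-P_{\le N/2}$ for dyadic $N\ge2$.

We use the uncertainty principle $\|f\|_2^2\lesssim\|xf\|_2\|\nabla f\|_2$, and Strauss' inequality for radial $f$,
\begin{equation}\label{strauss}
|x|^{d-1}|f(x)|^2\lesssim\|f\|_2\big\|\nabla|f|\big\|_2.
\end{equation}
By the weak type maximal inequality, for any $0\le\omega\in L^1(\R)$ and any interval $I$ there is $t_1\in I$ such that
\begin{equation}\label{maximal}
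\int_{|s-t_1|\le h}\omega(s)\,ds\lesssim h|I|^{-1}\|\omega\|_{L^1(\R)}\quad\mbox{for all }h>0.
\end{equation}

\subsection{Linear Schr\"odinger operator}
Besides the Strichartz estimates and the dispersive estimate $\|e^{ih\Delta}f\|_r\lesssim|h|^{-d(\frac12-\frac1r)}\|f\|_{r'}$, $r\ge2$ (see \cite{Caz}), we need the following.

\begin{lem}\label{lem:linear}
\textup{(i)} For $N\ge2$, $h>0$ and $|x-y|\le\frac12Nh$, the kernel of $P_Ne^{ih\Delta}$ is $O_n(N^d(N^2h)^{-n})$ for every $n$.

\textup{(ii)} If $f$ is radial on $\R^3$, then $\|e^{ih\Delta}f\|_\infty\lesssim|h|^{-\frac12}\int_0^\infty|f'(r)|\,r\,dr$.

\textup{(iii)} In one dimension, for $0\le h\le3$ and $N\ge1$,
$$
\|e^{ih\partial_y^2}f\|_\infty\lesssim\|f\|_\infty+\|f'\|_2,\qquad
\Big\|P_N\int_0^he^{i(h-s)\partial_y^2}H(s)\,ds\Big\|_\infty\lesssim\|H\|_{L^1_yL^2_s}.
$$
Here $H$ may be an $L^2_s$-valued measure in $y$.
\end{lem}
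\begin{proof}
Part (i) is non-stationary phase. For (ii), $re^{ih\Delta}f$ is the one-dimensional evolution of the odd extension of $rf$. Hence $\|e^{ih\Delta}f\|_\infty\le\|e^{ih\partial_r^2}(rf)'\|_\infty$, and we use the dispersive estimate and $\int_0^\infty|f|\,dr\le\int_0^\infty|f'|r\,dr$. In (iii), $P_1e^{ih\partial_y^2}$ has a Schwartz kernel. For $N\ge2$ we use Bernstein's inequality and the dual of the smoothing estimate $\||\partial_y|^{1/2}e^{is\partial_y^2}f\|_{L^\infty_yL^2_s}\lesssim\|f\|_2$ of \cite{KPV}.
\end{proof}

\subsection{The truncated equation}\label{sec:trunc}
Let $q=\frac4{d-1}$, so that $\frac4d<q<\frac4{d-2}$. For $k\ge2$ define $V_k$ by
$$
V_k(a)=a^p\quad(0\le a\le k),\qquad \frac{aV_k'(a)}{V_k(a)}=q+(p-q)\chi_{\le k}(a)\quad(a>0),
$$
and put $F_k(z)=V_k(|z|)z$ and $G_k(z)=2\int_0^{|z|}V_k(a)a\,da$. The function $G_k$ is convex. Uniformly in $k$, we have $G_k(2z)\lesssim G_k(z)$ and
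\begin{equation}\label{structure}
\tfrac{q+2}2G_k(z)\le F_k(z)\bar z\le\tfrac{p+2}2G_k(z),\qquad|D^jF_k(z)|\lesssim|z|^{p+1-j},\quad j=0,1,2.
\end{equation}
The equation
\begin{equation}\label{NLSk}
i\partial_tu_k+\Delta u_k=F_k(u_k),\qquad u_k(0)=u_0,
\end{equation}
is defocusing and energy-subcritical. By the standard theory \cite[Chapters 4--7]{Caz}, it is globally well-posed in $H^1$ with uniqueness in $L^\infty_tH^1_x$, it conserves the mass and $\int|\nabla u_k|^2+G_k(u_k)$, and it propagates the conditions $u_k\in H^2$ and $xu_k\in L^2$. With $J=x+2it\nabla$, which commutes with $i\partial_t+\Delta$, the pseudo-conformal law reads
$$
\frac d{dt}\Big(\|Ju_k\|_2^2+4t^2\int G_k(u_k)\Big)=4t\int\big[(d+2)G_k(u_k)-dF_k(u_k)\bar u_k\big].
$$
The integrand on the right is nonpositive, by \eqref{structure} and $dq>4$. Therefore
\begin{equation}\label{uniform}
\|u_k(t)\|_{H^1}+\|Ju_k(t)\|_2\lesssim1,\qquad\big\|\nabla|u_k(t)|\big\|_2^2+\int G_k(u_k(t))\lesssim\langle t\rangle^{-2}.
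\end{equation}
In all our cases $p\ge2$, so $|F_k(z)|\lesssim|z|G_k(z)^{1/2}+G_k(z)$. Hence, for $\lambda>0$,
\begin{equation}\label{FL1}
\|F_k(u_k(t))\|_1\lesssim\langle t\rangle^{-1},\qquad\int_{|u_k(t)|>\lambda}|F_k(u_k(t))|\,dx\lesssim\lambda^{-1}.
\end{equation}

On bounded time intervals $u_k$ is bounded in $H^1$, $xu_k$ in $L^2$, and $\partial_tu_k$ in $H^{-d}$. So a subsequence converges in $C_{loc}(\R;L^2)$. A \emph{limit solution} is any such limit $u$. By \eqref{FL1}, $F_k(u_k)\to|u|^pu$ in $L^1_{loc}$, so $u$ solves \eqref{NLS} in the sense of distributions. It conserves the mass, and by Fatou's lemma
\begin{equation}\label{limit}
E(u(t))\le E(u_0),\qquad\|u(t)\|_{p+2}^{p+2}\lesssim\langle t\rangle^{-2}.
\end{equation}
On a compact subinterval of $[0,T_{max})$ the classical solution is bounded, so it equals $u_k$ for all large $k$.

\emph{From here to the end of Section 5 we write $u,F,G$ for $u_k,F_k,G_k$.}

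\subsection{Some basic lemmas}
Let $w\in C(I;H^2)$ solve $i\partial_tw+\Delta w=g$, with $g\in C(I;L^2)$. Put $j=\Im(\bar w\nabla w)$, and suppose that
\begin{equation}\label{bracket}
2\Re(g\nabla\bar w)-\nabla\Re(g\bar w)=-\nabla\Pi+\mathbf f
\end{equation}
with $\Pi$ and $\mathbf f$ integrable. A direct computation gives, in the sense of distributions,
\begin{align}
\partial_t|w|^2&=-2\operatorname{div}j+2\Im(g\bar w),\label{mass}\\
\partial_tj_l&=-2\sum_n\partial_n\Re(\partial_l\bar w\,\partial_nw)+\tfrac12\partial_l\Delta|w|^2-\partial_l\Pi+\mathbf f_l.\label{momentum}
\end{align}

\begin{lem}\label{lem:local}
If $|I|\le1$, $0<\rho\le1$, and $w$ vanishes at the left endpoint of $I$, then
$$
\|xw\|_{L^\infty_tL^2_x}\lesssim(|I|+\rho)\|w\|_{L^\infty_tH^1_x}+|I|\,\|xg\|_{L^\infty_tL^2(|x|\ge\rho)}.
$$
\end{lem}
\begin{proof}
Let $\varphi=\min\{(|x|-\rho)_+,R\}$. By \eqref{mass}, $\frac d{dt}\|\varphi w\|_2\le2\|\nabla w\|_2+\|\varphi g\|_2$. Integrate and let $R\to\infty$.
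\end{proof}

Next are the Morawetz estimates of Lin and Strauss \cite{LS} and of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT04,CKSTT08}.

\begin{lem}\label{lem:Morawetz}
Let $d=3$. The solution $u$ of \eqref{NLSk} satisfies
\begin{equation}\label{Mor}
\int_\R\int_{|x|\le R}|\nabla u|^2+G(u)\,dxdt\lesssim R\quad\mbox{for all }R>0.
\end{equation}
If $w$ is as above, with $\|w\|_{L^\infty_tL^2_x}\le\mu$ and $\|\nabla w\|_{L^\infty_tL^2_x}\lesssim1$, then
\begin{equation}\label{IMor}
\|w\|_{L^4_{tx}}^4\lesssim\mu^3+\mu\|\Im(g\bar w)\|_{L^1_{tx}}+\mu^2\|\mathbf f\|_{L^1_{tx}}+\mu^2\int_I\sup_y\int\frac{\Pi_-(t,x)}{|x-y|}\,dxdt,
\end{equation}
where $\Pi_-=\max\{-\Pi,0\}$ and the norms are over $I\times\R^3$.
\end{lem}
\begin{proof}
For $w=u$ we have $\mathbf f=0$ and $\Pi=F(u)\bar u-G(u)\ge G(u)$. Test \eqref{momentum} against $\nabla a$, where $a=(R^2+|x|^2)^{1/2}$. Since $|\nabla a|\le1$, $\nabla^2a\ge R^2a^{-3}$ and $\Delta^2a\le0$, we get \eqref{Mor}.

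For \eqref{IMor}, differentiate $\iint|w(y)|^2\frac{x-y}{|x-y|}\cdot j(x)\,dxdy=O(\mu^3)$ by means of \eqref{mass} and \eqref{momentum}. The term $\frac12\nabla\Delta|w|^2$ contributes $4\pi\int|w|^4$. The first terms on the right of \eqref{mass} and \eqref{momentum} have a nonnegative total contribution, by the convexity of $|x|$ and the Cauchy--Schwarz inequality. The remaining terms give the right side of \eqref{IMor}.
\end{proof}

\section{The outgoing waves}
In Sections 3 and 4 we are in case (a), and all functions are radial. Since $p$ is even and $p>\frac4{d-2}$, we have $(d-1)p>d+2$. Fix $\sigma$ with
\begin{equation}\label{sigma}
\frac d2+1<\sigma<\frac{(d-1)p}2.
\end{equation}

\subsection{Definition and basic properties}
\begin{definition}
The spaces $Y$ and $Y_+$ consist of the radial functions with finite norms
$$
\|f\|_Y=\|f\|_{H^1}+\sup_{N\ge1}N^{1+\sigma}\big\|\langle x\rangle^{-\sigma}P_Nf\big\|_2,\qquad\|f\|_{Y_+}=\sup_{h\ge0}\|e^{ih\Delta}f\|_Y.
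$$
\end{definition}
An element of $Y_+$ need not be smoother than $H^1$ globally, but its energy at frequency $N$ stays far from the origin at all positive times. Both spaces are complete, and their closed balls are closed in $L^2$. The operators $e^{ih\Delta}$, $h\ge0$, are contractions on $Y_+$, and
\begin{equation}\label{besov}
\|f\|_{Y_+}\lesssim\sup_NN^{1+\sigma}\|P_Nf\|_2.
\end{equation}

\begin{lem}\label{lem:Y}
If $\|f\|_Y\le1$, then $f\in C^2$ and
\begin{equation}\label{pointwise}
|f(x)|\lesssim\langle x\rangle^{-\frac{d-1}2},\qquad|\nabla f(x)|+|\Delta f(x)|\lesssim\langle x\rangle^{\sigma-\frac{d-1}2}.
\end{equation}
Moreover, $\|f_1\cdots f_{p+1}\|_{Y_+}\lesssim\prod_i\|f_i\|_Y$.
\end{lem}
\begin{proof}
Littlewood--Paley kernels decay rapidly, so Bernstein's inequalities hold with the weight $\langle x\rangle^{-\sigma}$:
$$
\|\langle x\rangle^{-\sigma}\nabla^nP_Nf\|_2\lesssim N^{n-1-\sigma},\qquad\|\langle x\rangle^{-\sigma}\nabla^nP_Nf\|_\infty\lesssim N^{n+\frac d2-1-\sigma}.
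$$
By \eqref{sigma}, these are summable for $n\le3$ and $n\le2$ respectively. The second bound gives $f\in C^2$ and \eqref{pointwise} for $|x|\le1$. For $|x|\ge1$ apply \eqref{strauss} to $f$, $\langle x\rangle^{-\sigma}|\nabla f|$ and $\langle x\rangle^{-\sigma}\Delta f$.

Now let $\|f_i\|_Y\le1$. The product is bounded in $L^2$. If $c=c(p)$ is a small dyadic number and $cN\ge1$, then
$$
P_N(f_1\cdots f_{p+1})=P_N\sum_i\Big(\prod_{l<i}P_{\le cN}f_l\Big)(f_i-P_{\le cN}f_i)\prod_{l>i}f_l.
$$
By \eqref{pointwise} and \eqref{sigma}, the product of the $p$ factors with $l\ne i$ is $O(\langle x\rangle^{-\sigma})$. Hence the right side is $O(N^{-1-\sigma})$ in $L^2$, and we conclude by \eqref{besov}.
\end{proof}

Consequently the nonlinear flow preserves the outgoing property.

\begin{cor}\label{cor:flow}
Let $\|f\|_{Y_+}\le B$. If $\tau$ is small and $k$ is large in terms of $B$, then the solution of $i\partial_tU+\Delta U=F(U)$, $U(0)=f$, also solves the equation in \eqref{NLS} on $[0,\tau]$, and
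$$
\sup_{0\le t\le\tau}\|U(t)\|_{Y_+}\le\|f\|_{Y_+}+C(B)\tau.
$$
\end{cor}
\begin{proof}
By Lemma \ref{lem:Y}, the Duhamel map of \eqref{NLS} is a contraction on the set of $U\in C([0,\tau];H^1)$ with $\sup_t\|U(t)\|_{Y_+}\le2B$. Its fixed point obeys the stated estimate and $|U|\lesssim B$. So for large $k$ it is the solution of the truncated equation.
\end{proof}

\subsection{Emitted waves are outgoing}
We measure sources in the norm
$$
\|g\|_*=\|g\|_1+\big\||x|^\sigma(|g|+|\nabla g|)\big\|_{L^2(|x|\ge1)},
$$
which requires no regularity near the origin.

\begin{lem}\label{lem:emit}
There is $C_0=C_0(d,\sigma)$ with the following property. Let $0<\theta\le1$, let $I\subset(-\infty,t-\theta]$ be a bounded interval, and let $z=\int_Ie^{i(t-s)\Delta}g(s)\,ds$. Then
$$
\|z\|_{Y_+}\lesssim\theta^{-C_0}\Big(\|z\|_{H^1}+\sup_{s\in I}\|g(s)\|_*\Big).
$$
\end{lem}
\begin{proof}
Normalize the bracket to be $1$. Since $e^{ih\Delta}z$ has the same form as $z$ for $h\ge0$, it suffices to bound $\|z\|_Y$. If $N\theta\le16$, we use $\|P_Nz\|_2\lesssim N^{-1}\lesssim\theta^{-\sigma}N^{-1-\sigma}$. The bound $\|P_Nz\|_2\lesssim N^{-1}$ also handles the region $|x|\ge N\theta/4$, where $\langle x\rangle^{-\sigma}\lesssim(N\theta)^{-\sigma}$.

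Now let $N\theta>16$ and $|x|\le N\theta/4$. With $h=t-s\ge\theta$, split $g(s)$ by means of $\chi_{\le Nh/8}$. The outer piece is $O((Nh)^{-\sigma})$ in $H^1$, so its contribution to $\|P_Nz\|_2$ is at most a constant times
$$
N^{-1}\int_\theta^\infty(Nh)^{-\sigma}dh\lesssim\theta^{1-\sigma}N^{-1-\sigma}.
$$
By Lemma \ref{lem:linear} (i), the inner piece contributes $O(N^{\frac{3d}2-2n}\theta^{1-n})$ to the norm in $L^2(|x|\le N\theta/4)$. Take $2n\ge\frac{3d}2+1+\sigma$.
\end{proof}

By \eqref{strauss} and \eqref{uniform}, $|u|^p\lesssim|x|^{-\sigma}\langle t\rangle^{-1}$ for $|x|\ge1$. With \eqref{FL1} this gives
\begin{equation}\label{Fstar}
\|F(u(t))\|_*\lesssim\langle t\rangle^{-1}.
\end{equation}
In the formula
$$
e^{ih\Delta}u(t)=e^{i(t+h)\Delta}u_0-i\int_0^te^{i(t+h-s)\Delta}F(u(s))\,ds,
$$
the integral is bounded in $H^1$, because the other two terms are. So Lemma \ref{lem:emit} and \eqref{besov} yield
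\begin{equation}\label{old}
\sup_{t\ge0}\|e^{ih\Delta}u(t)\|_{Y_+}\lesssim h^{-C_0},\qquad0<h\le1.
\end{equation}
This and Corollary \ref{cor:flow} prove Proposition \ref{prop:intro}.

\section{Estimates on the recently emitted wave}
Put $K=4(C_0+d)$ and $\E(w)=\int|\nabla w|^2+|w|^2+G(w)\,dx$.

\begin{definition}
We say that $u(t_0)$ has a \emph{$(B,\tau)$-decomposition} if $u(t_0)=f+w_0$, where $w_0\in H^2$ and
$$
\|f\|_{Y_+}\le B,\quad\E(w_0)\le\tau^K,\quad\|xw_0\|_2^2\le\tau^{K+3},\quad\|e^{i\tau\Delta}w_0\|_{Y_+}\le\tau.
$$
\end{definition}

\begin{prop}\label{prop:step}
For each $B_1$ there are $\tau_0,k_0,C_1>0$ such that the following holds for $B\le B_1$, $\tau\le\tau_0$ and $k\ge k_0$. If $u(t_0)$ has a $(B,\tau)$-decomposition, then $u(t_0+\tau)$ has a $(B+C_1\tau,\frac\tau2)$-decomposition.
\end{prop}

The proof occupies the next three subsections, in which constants may depend on $B_1$. We translate time so that $t_0=0$, work on $[0,\tau]$, and write $\ep=\tau^K$. Let $U$ be the solution with data $f$ from Corollary \ref{cor:flow}. By Lemma \ref{lem:Y} and the equation,
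\begin{equation}\label{Ubound}
|U|\lesssim\langle x\rangle^{-\frac{d-1}2},\qquad|\nabla U|+|\partial_tU|\lesssim\langle x\rangle^{\sigma-\frac{d-1}2}.
\end{equation}
Set $w=u-U$, so that $i\partial_tw+\Delta w=g:=F(U+w)-F(U)$. Define
$$
\Gamma=G(U+w)-G(U)-2\Re\big(F(U)\bar w\big),\quad Q=g-DF(U)w,\quad\Pi=\Re(g\bar w)-\Gamma.
$$
By convexity $\Gamma\ge0$. The real linear map $DF(U)$ is symmetric, so for any space or time derivative $\partial$,
\begin{equation}\label{dGamma}
\partial\Gamma=2\Re(g\,\partial\bar w)+2\Re(Q\,\partial\bar U).
\end{equation}
In particular, \eqref{bracket} holds with this $\Pi$ and $\mathbf f=-2\Re(Q\nabla\bar U)$. Both $u$ and $U$ belong to $H^2$ and have finite variance, which justifies the identities below.

\subsection{Energy estimate}
We first claim the pointwise bounds
\begin{gather}
|g||w|+|Q|+\Gamma\lesssim|w|^2+G(w)\lesssim|w|^2+\Gamma,\qquad|g|\lesssim|w|+G(w),\label{alg1}\\
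2\Gamma-d\,\Pi\le C|w|^2.\label{alg2}
\end{gather}
For bounded $w$ they follow from Taylor's formula. If $|w|$ is large compared with $1+|U|$, then $G(w)\sim G(u)\sim|F(u)||w|$ and $\Gamma=G(u)+O(|w|)$, which gives \eqref{alg1}. Also, by \eqref{structure},
$$
2\Gamma-d\,\Pi=(d+2)\Gamma-d\Re(g\bar w)\le\Big(2-\frac{dq}2+\frac C{|w|}\Big)G(u)+C|w|.
$$
Since $dq>4$, this gives \eqref{alg2}.

Next, by \eqref{Ubound} and \eqref{sigma}, at any point where $|w|\lesssim\langle x\rangle^{-\frac{d-1}2}$ we have
\begin{equation}\label{alg3}
|g|\lesssim\langle x\rangle^{-\sigma}|w|,\qquad|Q|\big(|\nabla U|+|\partial_tU|\big)\lesssim|w|^2.
\end{equation}
By \eqref{strauss}, this applies for $|x|\ge1$.

\begin{lem}\label{lem:energy}
On $[0,\tau]$, the bounds \eqref{alg3} hold for $|x|\ge\tau^2$, and
$$
\E(w)\lesssim\ep,\qquad\|g\|_*\lesssim\ep^{\frac12},\qquad\|xw\|_2^2\lesssim\tau^2\ep,\qquad\|w\|_2^2\lesssim\tau\ep.
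$$
\end{lem}
\begin{proof}
From the equation and \eqref{dGamma},
\begin{equation}\label{relenergy}
\frac d{dt}\int|\nabla w|^2+\Gamma=2\Re\int Q\,\partial_t\bar U.
\end{equation}
The right side is $O(\E(w))$, by \eqref{alg1} for $|x|\le1$ and \eqref{alg3} for $|x|\ge1$. So is $\frac d{dt}\|w\|_2^2$. Gronwall's inequality and \eqref{alg1} give $\E(w)\lesssim\ep$. Then $|w|\lesssim\ep^{1/2}|x|^{-\frac{d-1}2}$. As $K\ge2d$, \eqref{alg3} holds for $|x|\ge\tau^2$.

By \eqref{alg1} and \eqref{alg3}, $\|g\|_1\lesssim\ep^{1/2}$. For $|x|\ge1$, write $\nabla g=DF(u)\nabla w+(DF(u)-DF(U))\nabla U$ to get
$$
|x|^\sigma(|g|+|\nabla g|)\lesssim|w|+|\nabla w|+\ep^{\frac12}|\nabla U|.
$$
This proves the bound on $\|g\|_*$. By \eqref{mass},
\begin{equation}\label{variance}
\frac d{dt}\|xw\|_2^2=4\int x\cdot j+2\int|x|^2\Im(g\bar w),
\end{equation}
and splitting the last integral at $|x|=\tau^2$ gives
\begin{equation}\label{source}
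\int|x|^2|g||w|\lesssim\tau^4\ep+\|xw\|_2^2.
\end{equation}
Since $|\int x\cdot j|\lesssim\ep^{1/2}\|xw\|_2$, we obtain $\|xw\|_2\lesssim\tau\ep^{1/2}$. The last claim is the uncertainty principle.
\end{proof}

\subsection{Pseudo-conformal estimate}
Here $J=x+2it\nabla$ refers to the translated time.

\begin{lem}\label{lem:pc}
On $[0,\tau]$ we have $\mathcal V(t):=\|Jw\|_2^2+4t^2\int\Gamma\lesssim\tau^3\ep$.
\end{lem}
\begin{proof}
We have $\mathcal V=\|xw\|_2^2-4t\int x\cdot j+4t^2\int(|\nabla w|^2+\Gamma)$, and by \eqref{momentum},
$$
\frac d{dt}\int x\cdot j=2\|\nabla w\|_2^2+d\int\Pi-2\Re\int Q\,x\cdot\nabla\bar U.
$$
Together with \eqref{relenergy} and \eqref{variance}, this yields
$$
\mathcal V'=2\int|x|^2\Im(g\bar w)+4t\int(2\Gamma-d\,\Pi)+8t\Re\int Q\,(x\cdot\nabla\bar U+t\partial_t\bar U).
$$
We apply Lemma \ref{lem:energy}. The first term is $O(\tau^2\ep)$ by \eqref{source}. The second is at most $C\tau\|w\|_2^2\lesssim\tau^2\ep$ by \eqref{alg2}. In the third we use \eqref{alg1} for $|x|\le\tau^2$ and \eqref{alg3} elsewhere, and bound it by a constant times
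$$
\tau^2\ep+\tau\|xw\|_2\|w\|_2+\tau^2\|w\|_2^2\lesssim\tau^2\ep.
$$
Since $\mathcal V(0)\le\tau^3\ep$, the lemma follows.
\end{proof}

\subsection{The new decomposition}
\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $t'=\tau-\tau^2$, and write $w(\tau)=z+w_1$, where
\begin{align*}
z&=e^{i\tau^2\Delta}w(t')=e^{i\tau\Delta}w_0-i\int_0^{t'}e^{i(\tau-s)\Delta}g(s)\,ds,\\
w_1&=-i\int_{t'}^\tau e^{i(\tau-s)\Delta}g(s)\,ds.
\end{align*}
A Duhamel integral of $g$ over a subinterval of $[0,\tau]$ is the difference of the free evolutions of two values of $w$, so it is $O(\ep^{1/2})$ in $H^1$. Apply Lemma \ref{lem:emit} with $\theta=\tau^2$ and with $\theta=\tau/2$. For small $\tau$ we get
$$
\|z\|_{Y_+}\le\tau+C\tau^{\frac K2-2C_0}\le2\tau,\qquad\|e^{i\frac\tau2\Delta}w_1\|_{Y_+}\le C\tau^{\frac K2-C_0}\le\frac\tau2.
$$
Thus $u(\tau)=f_1+w_1$, where $f_1=U(\tau)+z$ satisfies $\|f_1\|_{Y_+}\le B+C_1\tau$.

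Lemma \ref{lem:local} on $[t',\tau]$, with $\rho=\tau^2$, and \eqref{alg3} give
\begin{equation}\label{xw1}
\|xw_1\|_2^2\lesssim\tau^4\ep.
\end{equation}
Since $J$ commutes with the linear equation, Lemma \ref{lem:pc} gives
$$
\|(x+2i\tau\nabla)w_1\|_2\le\|Jw(\tau)\|_2+\|Jw(t')\|_2\lesssim\tau^{\frac32}\ep^{\frac12}.
$$
Comparing the last two bounds, we find $\|\nabla w_1\|_2^2\lesssim\tau\ep$. The uncertainty principle then gives $\|w_1\|_2^2\lesssim\tau\ep$. As $z$ is bounded, $G(w_1)\lesssim G(w(\tau))+|w_1|^2$. Moreover $\int G(w(\tau))\lesssim\tau\ep$, by \eqref{alg1} and Lemmas \ref{lem:energy} and \ref{lem:pc}. Hence
$$
\E(w_1)\lesssim\tau\ep=\tau^{K+1}.
$$
For small $\tau$, this and \eqref{xw1} imply $\E(w_1)\le(\tau/2)^K$ and $\|xw_1\|_2^2\le(\tau/2)^{K+3}$.
\end{proof}

\subsection{Regularity for large times}
We return to the original time variable.

\begin{prop}\label{prop:a}
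In case \textup{(a)} there is $T_*$ such that $\sup_{t\ge T_*}\|u(t)\|_{Y_+}\lesssim1$ for all large $k$.
\end{prop}
\begin{proof}
Let $t_0\ge2$ and $f=e^{i\Delta}u(t_0-1)$. By \eqref{old}, $\|f\|_{Y_+}\le B_0$, with $B_0$ independent of $t_0$ and $k$. Take $B_1=B_0+1$ in Proposition \ref{prop:step}, and decrease $\tau_0$ so that $2C_1\tau_0\le1$.

On $[t_0-1,t_0]$ let $w(t)=u(t)-e^{i(t-t_0)\Delta}f$. This function vanishes at $t_0-1$ and has source $F(u)$. By \eqref{uniform}, $\|w\|_{H^1}+\|Jw\|_2\lesssim1$. By Lemma \ref{lem:local} and \eqref{Fstar}, $\|xw\|_2\lesssim1$. Hence $\|\nabla w\|_2\lesssim t_0^{-1}$. Also $\|P_1w\|_2\lesssim t_0^{-1}$ by \eqref{FL1}, so $\|w\|_{H^1}\lesssim t_0^{-1}$. Now use Lemma \ref{lem:local} again, the bound $G(w(t_0))\lesssim G(u(t_0))+|w(t_0)|^2$, and Lemma \ref{lem:emit}. We obtain
$$
\|xw(t_0)\|_2^2+\E(w(t_0))\lesssim t_0^{-2},\qquad\|e^{i\tau_0\Delta}w(t_0)\|_{Y_+}\lesssim\tau_0^{-C_0}t_0^{-1}.
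$$
So $u(t_0)$ has a $(B_0,\tau_0)$-decomposition for all large $t_0$, uniformly in $k$.

Iterating Proposition \ref{prop:step}, we get a $(B_1,2^{-n}\tau_0)$-decomposition $u(t_n)=f_n+w_n$ at each time $t_n=t_0+2\tau_0(1-2^{-n})$. Since $w_n\to0$ in $L^2$, we have $f_n\to u(t_0+2\tau_0)$ in $L^2$. Therefore $\|u(t_0+2\tau_0)\|_{Y_+}\le B_1$.
\end{proof}

\section{Estimates in three dimensions}
In this section $d=3$ and $p>4$ is real. For each $k$, $u\in C(\R;H^2)\subset C(\R;L^\infty)$.

\subsection{A regularity criterion for radial solutions}\label{sec:rad3}
Let $u$ be radial. Fix $\beta\in(1-\frac2p,1-\frac1p)$ and put $b_0=\frac{1-\beta}2$. Choose $\delta>0$ such that $b=b_0+\delta<\frac1p$. Then $\nu=1-pb\in(0,\frac12)$. Define
$$
D(t)=\int\big(|\nabla u|^2+G(u)\big)|x|^{\delta-1}\,dx.
$$

\begin{prop}\label{prop:good}
Suppose that $t_0\ge0$ and
\begin{equation}\label{good}
\int_{|t-t_0|\le\tau}D(t)\,dt\le A\tau^\beta\quad\mbox{for all }0<\tau\le1.
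\end{equation}
Then there is $h_0=h_0(A)>0$ such that $\|u(t_0+h)\|_\infty\lesssim_Ah^{-b}$ for $0<h\le h_0$.
\end{prop}
\begin{proof}
\emph{Step 1. The exterior region.} We claim that
\begin{equation}\label{exterior}
|u(t,x)|\lesssim|x|^{-2b}\quad\mbox{if }|t-t_0|\le|x|^2.
\end{equation}
By \eqref{strauss} we may assume that $\tau=|x|^2$ is small. The function $\tilde u(t,r)=\tau^{1/p}u(t_0+\tau t,\sqrt\tau r)$ solves the truncated equation with a rescaled nonlinearity $\tilde F$, which obeys the derivative bounds in \eqref{structure}. By \eqref{good},
$$
\int_{-2}^1\int_0^\infty|\tilde u_r|^2r^{1+\delta}\,drdt\lesssim\eta^2,\qquad\eta=\tau^{\frac1p-b_0-\frac\delta4}.
$$
Choose $r_0\in[\frac12,1]$ with $\int_{-2}^1|\tilde u_r(t,r_0)|^2dt\lesssim\eta^2$, and $t_1\in[-2,-1]$ with $\int|\tilde u_r(t_1,r)|^2r^{1+\delta}dr\lesssim\eta^2$. The even function $v(t,y)=\tilde u(t,r_0+|y|)$ solves the one-dimensional equation
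$$
i\partial_tv+\partial_y^2v=\tilde F(v)+H,\qquad H=-\frac2r\tilde u_r\Big|_{r=r_0+|y|}+2\tilde u_r(t,r_0)\,\delta_{y=0}.
$$
By the Cauchy--Schwarz inequality, on the time interval $[t_1,1]$,
$$
\|H\|_{L^1_yL^2_t}+\|v_y\|_{L^2_{ty}}+\|v(t_1)\|_\infty+\|v_y(t_1)\|_2\lesssim\eta.
$$
The energy gives $\|v_y(t)\|_2\lesssim\tau^{-1/4}$, so the frequencies above $\tau^{-2}$ contribute $O(\tau^{3/4})=O(\eta)$ to $\|v(t)\|_\infty$. For the lower frequencies we use Duhamel's formula and Lemma \ref{lem:linear} (iii). Thus $X(t)=\sup_{[t_1,t]}\|v\|_\infty$ satisfies
$$
X(t)\lesssim\eta\log\tfrac1\tau+X(t)^{p+1}+\eta X(t)^p.
$$
By continuity $X(1)\lesssim\eta\log\frac1\tau\lesssim\tau^{\frac1p-b}$, which gives \eqref{exterior}.

\emph{Step 2. The earlier times.} Let $t=t_0+h$ with $h$ small. We estimate $\|u(t)\|_\infty$ by Duhamel's formula from time $0$. The linear term is $O(1)$. So is the contribution of the times $s\le t_0-\frac12$, by \eqref{FL1}. Divide the remaining times $s\le t_0+\frac h2$ into intervals $I_\tau$, with $\tau=h,2h,4h,\ldots$ and $\tau\le1$, on which $|s-t_0|\le\tau$ and $t-s\sim\tau$. On $I_\tau$, split $F(u)$ by means of $\chi_{\le\sqrt\tau}$.

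For the inner piece use the dispersive estimate, \eqref{good}, and $|F(u)|\lesssim\lambda^{p+1}+\lambda^{-1}G(u)$ with $\lambda=\tau^{-b}$. Its contribution is at most a constant times
$$
\tau^{-\frac32}\big(\tau^{\frac52}\lambda^{p+1}+\lambda^{-1}\tau^{\frac{1-\delta}2+\beta}\big)=\tau^{\nu-b}+\tau^{\frac{3\delta}2-b}\lesssim\tau^{-b}.
$$
For the outer piece put
$$
Z_\tau(s)=\int_0^\infty\min\{\tau^{-pb},r^{-2pb}\}\,|u_r(s,r)|\,r\,dr.
$$
Since $pb>\frac12$, the Cauchy--Schwarz inequality gives $Z_\tau\lesssim\tau^{\frac12-\frac\delta4-pb}D^{\frac12}$ and $Z_\tau\lesssim\tau^{\frac14-pb}\|\nabla u\|_2$. Hence
\begin{equation}\label{Z}
\|Z_\tau\|_{L^2(|s-t_0|\le\tau)}\lesssim\tau^{\nu-b+\frac{3\delta}4},\qquad\|Z_\tau\|_{L^\infty}\lesssim\tau^{-1}.
\end{equation}
By \eqref{exterior}, $\int|\partial_r(\chi_{\ge\sqrt\tau}F(u))|\,r\,dr\lesssim Z_\tau+\tau^{\frac12-(p+1)b}$ on $I_\tau$. By Lemma \ref{lem:linear} (ii) and \eqref{Z}, the outer piece contributes $O(\tau^{\nu-b})$. Summing in $\tau$, the times $s\le t_0+\frac h2$ contribute $O(h^{-b})$.

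\emph{Step 3. The recent times.} Let $W(h)=\sup_{0<h'\le h}(h')^b\|u(t_0+h')\|_\infty$. For $s\in[t_0+\frac h2,t]$, \eqref{exterior} gives $|u(s,r)|\lesssim(1+W(h))\min\{h^{-b},r^{-2b}\}$. By Lemma \ref{lem:linear} (ii), these times contribute at most a constant times
$$
(1+W(h))^p\int_{t-h/2}^t(t-s)^{-\frac12}Z_h(s)\,ds\lesssim(1+W(h))^ph^{\nu-b}.
$$
Here we used the first bound in \eqref{Z} for $t-s\ge h^4$, at the cost of a logarithm, and the second for $t-s\le h^4$. Thus $W(h)\lesssim1+h^\nu(1+W(h))^p$. As $W$ is continuous and $W(0+)=0$, the proposition follows.
\end{proof}

To pass to the limit in $k$, we need a version whose hypothesis does not involve arbitrarily small scales.

\begin{cor}\label{cor:good}
For each $A$ there is $\tau(A)>0$ with the following property. Let $0<\tau_1\le\tau(A)$ and $t_*\ge2\tau_1$, and suppose that
$$
\int_{|t-t_*|\le\tau}D(t)\,dt\le A\tau^\beta\quad\mbox{for }\tau_1\le\tau\le4.
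$$
Then $\|u(t)\|_\infty\lesssim_A\tau_1^{-b}$ for $|t-t_*|\le\frac12\tau_1$.
\end{cor}
\begin{proof}
Apply \eqref{maximal} to the restriction of $D$ to $|t-t_*|\le3\tau_1$. We get $t_0\in[t_*-2\tau_1,t_*-\tau_1]$ such that $\int_{|t-t_0|\le\tau}D\lesssim A\tau\tau_1^{\beta-1}\le A\tau^\beta$ for $\tau\le\tau_1$. For $\tau_1\le\tau\le1$ use the hypothesis with $3\tau$. So \eqref{good} holds with constant $CA$, and it suffices to take $3\tau(A)\le\min\{1,h_0(CA)\}$.
\end{proof}

\subsection{Solutions without symmetry}
\begin{prop}\label{prop:c}
In case \textup{(c)} there is $T_*$ such that $|u(t,x)|\le1$ for all $t\ge T_*$ and all $k$.
\end{prop}
\begin{proof}
Since $p<\frac92$, we can fix $\gamma\in(\frac32,2)$ with
\begin{equation}\label{gamma}
\gamma':=1+\frac{\frac32\gamma-1}{p-2}>\gamma.
\end{equation}
Let $\omega(t)=\int_{|u(t)|>1}|F(u(t))|\,dx$. We show that there are $\tau_0>0$ and $T_*$ such that for every $t_*\ge T_*$,
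\begin{equation}\label{morrey}
\int_{t_*-\tau}^{t_*}\omega(t)\,dt\le\tau^\gamma,\qquad\tau=2^{-n}\tau_0,\quad n\ge0.
\end{equation}
As $\gamma>1$, this forces $\omega=0$ almost everywhere on $[T_*,\infty)$, and the proposition follows by the continuity of $u$.

We take $\tau_0$ small and then $T_*$ large. By \eqref{FL1} we may assume that $\omega\le\tau_0^\gamma$ on $[T_*-2,\infty)$. This gives \eqref{morrey} for $n=0$. Assume \eqref{morrey} at the scales $\tau,2\tau,\ldots,\tau_0$. We prove it on $I=[t_*-\frac\tau2,t_*]$.

\emph{Step 1. The old wave is bounded.} By \eqref{maximal}, there is $t_1\in[t_*-\frac78\tau,t_*-\frac34\tau]$ such that
\begin{equation}\label{t1}
\int_{[t_1-h,t_1+h]\cap[t_*-\tau,t_*]}\omega\lesssim h\tau^{\gamma-1}\quad\mbox{for all }h>0.
\end{equation}
For $t_1<t\le t_*$ consider
$$
u_L(t)=e^{i(t-t_1)\Delta}u(t_1)=e^{it\Delta}u_0-i\int_0^{t_1}e^{i(t-s)\Delta}F(u(s))\,ds.
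$$
By the dispersive estimate and \eqref{FL1}, the first term and the integral over $s\le t-1$ are $o(1)$ in $L^\infty$ as $T_*\to\infty$. For $s\ge t-1$, write $F(u)=F^0+F^1$ with $F^0=\chi_{\le1}(|u|)F(u)$. By Sobolev's inequality and \eqref{uniform},
$$
\|e^{ih\Delta}F^0\|_\infty\lesssim h^{-\frac34}\|F^0\|_{W^{1,\frac43}}\lesssim h^{-\frac34}\Big(\int G(u)\Big)^{\frac14}\|u\|_{H^1},
$$
so $F^0$ also contributes $o(1)$. The contribution of $F^1$ is at most $\int_{t-1}^{t_1}(t-s)^{-3/2}\omega(s)\,ds$. For $s\le t_*-\tau$ we have $t-s\ge\frac18(t_*-s)$. Since $\gamma>\frac32$, the induction hypothesis and a dyadic summation bound this part by $O(\tau_0^{\gamma-3/2})$. For the rest we use \eqref{t1}.

Let $N=\tau^{-\gamma/2}$ and $U=P_{\le N}u_L$. For small $\tau_0$ and large $T_*$ we have shown that
\begin{equation}\label{Uinfty}
\|U(t)\|_\infty\le\tfrac14+C\tau^{\gamma-1}(t-t_1)^{-\frac12},\qquad t_1<t\le t_*.
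\end{equation}
On $I$ we have $t-t_1\ge\frac\tau4$, and so $|U|\le\frac12$ and $|\nabla U|\lesssim N$ there.

\emph{Step 2. The remainder has small mass.} The function $w=u-U$ solves $i\partial_tw+\Delta w=F(u)$. It satisfies $\|w\|_{H^1}\lesssim1$ and $\|w(t_1)\|_2^2\lesssim N^{-2}=\tau^\gamma$. Where $|u|\le1$ we bound $\Im(F(u)\bar w)$ by $|u||w|$. Elsewhere we use $\Im(F(u)\bar w)=-\Im(F(u)\bar U)$. Thus
$$
\|\Im(F(u)\bar w)\|_1\lesssim\|w\|_2+\omega\|U\|_\infty.
$$
By \eqref{t1} and \eqref{Uinfty}, $\int_{t_1}^{t_*}\omega\|U\|_\infty\lesssim\tau^\gamma+\tau^{2\gamma-\frac32}\lesssim\tau^\gamma$. Since $\gamma<2$, integrating \eqref{mass} gives, on $[t_1,t_*]$,
\begin{equation}\label{smallmass}
\|w\|_{L^\infty_tL^2_x}^2+\|\Im(F(u)\bar w)\|_{L^1_{tx}}\lesssim\tau^\gamma.
\end{equation}

\emph{Step 3. Interaction Morawetz estimate.} The identity \eqref{bracket} holds with
$$
\Pi=\Re(F(u)\bar w)-G(u),\qquad\mathbf f=-2\Re(F(u)\nabla\bar U).
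$$
On $I$ we have $\|\mathbf f(t)\|_1\lesssim1+N\omega(t)$, so $\|\mathbf f\|_{L^1_{tx}}\lesssim\tau+N\tau^\gamma\lesssim\tau^{\gamma/2}$. As $q=2$, \eqref{structure} gives $\Pi\ge|F(u)|(\frac12|u|-|U|)$. Hence $\Pi\ge0$ where $|u|\ge1$, and $\Pi_-\le|u|^2$ everywhere on $I\times\R^3$. By Hardy's inequality, $\int|u|^2|x-y|^{-1}dx\lesssim1$. Now \eqref{IMor} and \eqref{smallmass} give
$$
\int_I\int|w|^4\,dxdt\lesssim\tau^{\frac32\gamma}.
$$
On $I$, we have $|u|\le2|w|$ where $|u|>1$. By \eqref{FL1}, for any $\lambda\ge1$,
$$
\int_I\omega\lesssim\lambda^{p-3}\tau^{\frac32\gamma}+\lambda^{-1}\tau.
$$
Taking $\lambda^{p-2}=\tau^{1-\frac32\gamma}$, we get $\int_I\omega\le C\tau^{\gamma'}$. By \eqref{gamma}, this is at most $(\tau/2)^\gamma$ if $\tau_0$ is small. This closes the induction.
\end{proof}

\section{Proof of the main theorems}
We restore the index $k$, and let $u$ be a limit solution. By the symmetry $u(t)\mapsto\bar u(-t)$, it suffices to consider positive times.

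\subsection{Proof of Theorem \ref{thm:main}}
We claim that $u_k$ is bounded on $[T_*,\infty)\times\R^d$, uniformly for large $k$. In cases (a) and (c), this follows from Propositions \ref{prop:a} and \ref{prop:c}. In case (b), let $0<\rho\le1$. We use \eqref{Mor} on dyadic shells for $|x|\le\rho$, and the energy for $|x|\ge\rho^{-1}$. In between we use \eqref{uniform} and $2|t||\nabla u_k|\le|Ju_k|+|x||u_k|$. This gives
\begin{equation}\label{Dsmall}
\int_{|t-t_*|\le4}D_k(t)\,dt\lesssim\rho^\delta+\rho^{1-\delta}+\rho^{-3}\langle t_*\rangle^{-2}.
\end{equation}
So the left side tends to $0$ as $t_*\to\infty$, uniformly in $k$. Corollary \ref{cor:good}, with $A=1$ and $\tau_1=\tau(1)$, then applies for all large $t_*$. The claim follows, and $u$ is bounded on $[T_*,\infty)\times\R^d$.

On any interval where $u$ is bounded, it is an $L^\infty_tH^1_x$ solution of the truncated equation for large $k$. So it is continuous in $H^1$ there, it is determined by its value at one time, it conserves the energy, and it has locally finite Strichartz norms. Since $\frac{(d+2)p}2\ge p+2$, boundedness and \eqref{limit} give
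\begin{equation}\label{scatnorm}
u\in L^{\frac{(d+2)p}2}\big([T_*,\infty)\times\R^d\big).
\end{equation}
Let $r=\frac{2(d+2)}d$. For $I=[t_1,t_2]\subset[T_*,\infty)$ and $n=1$, the Strichartz and H\"older inequalities yield
\begin{equation}\label{stri}
\|u\|_{L^\infty(I;H^n)}+\|u\|_{L^r(I;W^{n,r})}\lesssim\|u(t_1)\|_{H^n}+\|u\|^p_{L^{\frac{(d+2)p}2}(I\times\R^d)}\|u\|_{L^r(I;W^{n,r})}.
\end{equation}
Divide $[T_*,\infty)$ into finitely many intervals on which the norm in \eqref{scatnorm} is small. We obtain $u\in L^rW^{1,r}$ and $|u|^pu\in L^{r'}W^{1,r'}$ on $[T_*,\infty)$. Hence $e^{-it\Delta}u(t)$ converges in $H^1$ as $t\to\infty$.\qed

\subsection{Proof of Theorem \ref{thm:dim}}
The set $S$ is closed, it is bounded by Theorem \ref{thm:main}, and $0\notin S$. Fix $\beta$ and $\delta$ as in Section \ref{sec:rad3}. By \eqref{Dsmall}, along a further subsequence the measures $D_k(t)\,dt$ converge weakly to a locally finite measure $\mu$. By the Vitali covering lemma, the set
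$$
S_\beta=\Big\{t:\ \limsup_{\tau\to0}\tau^{-\beta}\mu([t-\tau,t+\tau])=\infty\Big\}
$$
has zero $\beta$-dimensional Hausdorff measure.

Let $t_*>0$ and $t_*\notin S_\beta$. There is $A>0$ with $\mu([t_*-\tau,t_*+\tau])\le\frac14A\tau^\beta$ for all $\tau\le4$. Put $\tau_1=\min\{\tau(A),t_*/2\}$. For each of the finitely many dyadic $\tau\in[\tau_1,4]$, weak convergence gives $\int_{|t-t_*|\le\tau}D_k\le\frac12A\tau^\beta$ when $k$ is large. So the hypothesis of Corollary \ref{cor:good} holds for all large $k$, and $t_*$ is regular. Thus $S\cap(0,\infty)\subset S_\beta$. Let $\beta\downarrow1-\frac2p$.\qed

\subsection{Proof of Corollary \ref{cor:main}}
Suppose that $T_{max}>T_*$. The classical solution agrees with a limit solution, so it is bounded on $[T_*,T_{max})\times\R^d$. Hence $T_{max}=\infty$, and \eqref{scatnorm} holds. By the Gagliardo--Nirenberg inequality, \eqref{stri} also holds with $n=m$, since either $p$ is even or $m=2<p$. The argument following \eqref{stri} gives scattering in $H^m$, and $H^m\subset\dot H^{s_c}$.\qed

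\end{document}
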